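\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{obs}[thm]{Observation}
\numberwithin{equation}{section}

\newcommand{\Dn}{\mathbb{D}_n}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Bin}{Bin}

\title{Learning a random automaton in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a random deterministic finite automaton over a fixed alphabet can be learned in
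polynomial time from the labels of independent uniform words of any given length. Only the
transitions have to be random; the initial and the accepting states are arbitrary. When the words
have at least logarithmic length, the algorithm recovers the minimal automaton of the giant
component exactly. The proof combines the logarithmic diameter of the $d$-out random digraph with
a mixing theorem for several walks on it that are driven by the same word.
\end{abstract}

\section{Introduction and notations}

\subsection{The $d$-out model and random automata}

Fix an alphabet $\Sigma$ with $d\ge2$ letters. A \emph{transition table} on the set of states
$[n]=\{1,\dots,n\}$ assigns a state $x\cdot a$ to each state $x$ and letter $a$. We call $(x,a)$ an
\emph{edge} with source $x$ and target $x\cdot a$, and we write $x\cdot w$ for the state reached
from $x$ by reading the word $w$. Let $\Dn$ be the table whose $dn$ targets are independent and
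uniform on $[n]$. As a digraph, $\Dn$ is the \emph{$d$-out model}. Given its in-degrees, it is a
directed configuration model. Together with an initial state $x_0$ and a labelling
$\phi\colon[n]\to\{-1,1\}$, a table forms a deterministic finite automaton, which gives the label
$\phi(x_0\cdot w)$ to the word $w$.

Let $\diam(\Dn)$ be the largest finite distance in $\Dn$. The following theorem is due to
Addario-Berry, Balle and Perarnau~\cite{ABP}. It is also a case of the theorem of Cai and
Perarnau~\cite{CP} on the directed configuration model.

\begin{thm}[\cite{ABP,CP}]\label{thm:diam}
Let $\lambda_d\in(0,1)$ solve $\lambda_de^{-\lambda_d}=de^{-d}$. Then, in probability,
\[
 \frac{\diam(\Dn)}{\log n}\to\frac1{\log(1/\lambda_d)}+\frac1{\log d}.
\]
\end{thm}

The interest in this diameter comes from an identification problem. Trakhtenbrot and
Barzdin~\cite{TB} bounded it in order to show that a typical automaton is determined by its
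behaviour on words of length $O(\log n)$. An experimenter who chooses the words can therefore
reconstruct the automaton from polynomially many of them. It has remained open whether the same
can be done efficiently by an observer who only receives long random words and their
labels~\cite{AEKR,FR}. We show that it can.

An \emph{example of length $L$} is a pair $(W,\phi(x_0\cdot W))$, where $W$ is uniform on
$\Sigma^L$. It discloses no state, and no label of a proper prefix of $W$. The \emph{error} of
another automaton is the probability that it gives $W$ the wrong label. A nonempty set of states is
\emph{closed} if no edge leaves it. With high probability (whp), $\Dn$ has a unique minimal closed
set $V$, which is its giant strongly connected component~\cite{Grusho,CD}. Two states $x,y$ are
\emph{equivalent} if $\phi(x\cdot w)=\phi(y\cdot w)$ for all words $w$. The \emph{minimal
automaton of $V$} is the labelled table obtained from $V$ by identifying equivalent states.

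\begin{thm}\label{thm:main}
For every $d\ge2$ there are a constant $C$ and a randomised algorithm such that whp $\Dn$ has the
following property. Let $x_0$, $\phi$, $L\ge1$ and $\eps\in(0,1)$ be arbitrary. Given $n$, $\eps$
and access to independent examples of length $L$, the algorithm uses at most $(n/\eps)^C$ examples
and time at most $L(n/\eps)^C$, and with probability at least $3/4$:
\begin{enumerate}[\normalfont(i)]
\item it returns a deterministic finite automaton with error at most $\eps$;
\item if $L\ge C\log n$, it also returns the minimal automaton of $V$, up to isomorphism.
\end{enumerate}
\end{thm}

\begin{rem}
In the usual model of a random automaton the labels are independent fair signs. In
Theorem~\ref{thm:main} they may be chosen by an adversary who has seen the table. The success
probability can be amplified by repetition in the standard way. The exponent $C$ given by the
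proof is very large, and we make no claim that the algorithm is practical.
\end{rem}

Two states that read the same random word need about $n$ steps to meet
(Theorem~\ref{thm:meet}), so the final state is far from being determined by a short suffix.
Nevertheless, the algorithm finds $V$ using only the average label of the examples that end in $s$,
for words $s$ of length $O(\log n)$. The letters of $\Dn$ are not injective, so each of them
disturbs the stationary distribution. The size of the lasting disturbance is the rate at which two
walks meet, which is about $1/n$. We prove that after $O(\log n)$ further letters these
disturbances span all directions, with polynomially bounded coefficients. This allows us to
simulate the automaton on a long word of our own, until all the mass has gathered on a single
state, and then to follow that state through $V$.

What makes this work is a property of several walks driven by one word. Let $\Omega_k$ be the set
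of $k$-tuples of distinct states. Words act on tuples coordinatewise. For $z,y\in\Omega_k$ put
\[
 Q_k(z,y)=\frac1d\,\bigl|\{a\in\Sigma: z\cdot a=y\}\bigr| .
\]
Coordinates that meet stay together, so $Q_k^t(z,y)$ is the proportion of words $w\in\Sigma^t$ with
$z\cdot w=y$. For $k\ge2$ the matrix $Q_k$ is in general only substochastic. Our second result
says that a logarithmic power of it has rank one, to any polynomial precision.

\begin{thm}\label{thm:rank}
For all $d\ge2$, $k\ge1$ and $K>0$ there is a constant $C$ such that, if $t=t(n)$ is an integer
with $C\log n\le t\le\log^2n$, then whp
\begin{equation}\label{eq:minor}
 \bigl|Q_k^t(z,y)Q_k^t(z',y')-Q_k^t(z,y')Q_k^t(z',y)\bigr|\le n^{-K}
 \qquad(z,z',y,y'\in\Omega_k).
\end{equation}
\end{thm}

Distances and mixing in random digraphs are usually studied by growing an out-neighbourhood and an
in-neighbourhood until they meet, as in~\cite{BCS,CP}. On $\Omega_2$ one of the two would need at
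least about $n$ elements, and exploring it would expose a positive proportion of the table. We
instead write the sum of the squared minors in terms of four random words, and cancel almost all
terms by a switching. This exposes only $O(t)$ edges.

\subsection{Previous results on learning automata}\label{sec:previous}

Every automaton can be learned in polynomial time with membership and equivalence queries, by a
theorem of Angluin~\cite{Angluin}. From random examples alone, the problem is hard in the worst
case under cryptographic assumptions. This was shown by Kearns and Valiant~\cite{KV}, and for
uniform words by Daniely and Vardi~\cite{DV}. Random automata have therefore become the standard
test case. Lang~\cite{Lang} studied them experimentally, with words of logarithmic length.

The rigorous positive results for long words give the learner more information. Freund, Kearns,
Ron, Rubinfeld, Schapire and Sellie~\cite{FKRRSS} learn automata with random labels when the label
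of every prefix is observed. Angluin and Chen~\cite{AC} learn a random automaton when each word
comes with the state that it reaches. In the other direction, Angluin, Eisenstat, Kontorovich and
Reyzin~\cite{AEKR} showed that random automata cannot be learned efficiently by statistical queries
under arbitrary distributions on words. This leaves the uniform distribution open. Fish and
Reyzin~\cite{FR} posed that case as an open problem, and noted that no algorithm faster than
exhaustive search was known. We are not aware of any earlier polynomial algorithm for it.

The single random walk on a sparse random digraph is well understood. See~\cite{BCS} for its
mixing time and~\cite{ABP,CP2} for its smallest stationary value. Motivated by~\cite{FR},
Quattropani and Sau~\cite{QS} found the meeting time of two \emph{independent} walks on a random
automaton. For walks driven by a common word, Martinsson~\cite{Martinsson} showed that whp every
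pair of states is merged by some word of length $O(\log n)$. If the letters act as random
\emph{permutations}, the action on $k$-tuples is known to have a spectral gap~\cite{FJRST,Cassidy}.
Our algorithm does not apply to that model, in which walks never meet.

Several of our tools have precedents. Recovering a linear model from a matrix indexed by prefixes
and suffixes is the basis of~\cite{BBBKV,HKZ}. See also Balle's thesis~\cite{Balle} for such
methods and their possible use on random automata. Windows of logarithmic length are known to
suffice for some classes of hidden Markov models~\cite{HGKD,SKLV}. Liu and Moitra~\cite{LM}, who
have access to conditional queries, use a convex projection at each step to stop errors from
growing, and we use the same device. Our switching is modelled on the exchange of path endings of
Karlin and McGregor~\cite{KM}.

\subsection{Organisation of the paper}

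Section~\ref{sec:explore} describes how we expose $\Dn$. Theorem~\ref{thm:rank} is proved in
Section~\ref{sec:rank}. In Section~\ref{sec:pairs} we collect the properties of $\Dn$ that the
algorithm needs, and in Section~\ref{sec:sign} we turn them into linear algebra.
Section~\ref{sec:alg} gives the algorithm and proves Theorem~\ref{thm:main}. Two further
consequences appear in Section~\ref{sec:app}.

We write $\PP$ and $\EE$ when the table is random, and $\bP$ and $\bE$ when it is held fixed. We
always assume that $n$ is large enough.

\section{Exploring the automaton}\label{sec:explore}

An \emph{exploration} keeps a set of \emph{seen} states. It may declare a state to be seen, as a
starting point, or \emph{reveal} the target of a new edge whose source is seen. The target then
becomes seen. These choices may depend on the past and on independent randomness, so each
revealed target is uniform on $[n]$ given the past. A revealed edge is a \emph{collision} if its
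target had already been seen. A union bound over the positions of the collisions gives the
following.

\begin{lemma}\label{lem:coll}
If the number of starting points plus the number of revealed edges is at most $s$, then the
probability of at least $J$ collisions is at most $(s^2/n)^J$.
\end{lemma}

Most of our explorations are made by a group of \emph{tokens} that reads a word. In each
\emph{step} one letter is drawn and the tokens move one after another along the edges with that
letter. A token reveals its edge if this has not been done before. Two tokens \emph{meet} if they
end a step at the same state. A seen state is a \emph{tip} if none of its $d$ edges has been
revealed, and it is \emph{saturated} if all of them have.

\begin{obs}\label{obs:tip}
Suppose that the tokens of a group begin a step at distinct states, so that they use edges with
distinct sources. A token at a tip then reveals its edge. A token that reveals an edge without a
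collision ends the step at a tip, and another token can meet it there only by making a collision in
this step.
\end{obs}

Suppose that two tokens first meet at step $j$. We call the meeting \emph{clean} if the $2j$ states
that they occupy before it and the meeting state are all different.

\begin{lemma}\label{lem:clean}
Two tokens start at distinct states when no edge has been revealed, and first meet at step $j$.
Then there is a collision in the first $j$ steps. If there is only one, the meeting is clean.
\end{lemma}

\begin{proof}
By Observation~\ref{obs:tip}, both tokens stay at distinct tips until the first collision. Suppose
that there is only one collision. If it came before step $j$, the token that did not make it would
stay at tips and could not be met. So it comes at step $j$. In that step both tokens reveal edges
with the same target. The second of these edges is a collision, so the first is not.
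\end{proof}

\section{Walks driven by a common word}\label{sec:rank}

In this section we prove Theorem~\ref{thm:rank}. Put
\[
 J=\lceil2K\rceil+2k+2,\qquad b=J+4k .
\]
For $y\in[n]^k$, let $\chi(y)=1$ if the coordinates of $y$ are distinct and each of them can reach
at least $b$ states, and let $\chi(y)=0$ otherwise. Note that $\chi(y)$ is determined by the edges
whose sources are within distance $b$ of a coordinate of $y$. Write $B(z,z';y,y')$ for the
difference in~\eqref{eq:minor}. We will show that, if $C$ is large enough, then for all
$z,z'\in\Omega_k$,
\begin{equation}\label{eq:second}
 \EE\sum_{y,y'\in\Omega_k}\chi(y)\chi(y')B(z,z';y,y')^2\le n^{-J+1}.
\end{equation}
This implies the theorem. Indeed, sum~\eqref{eq:second} over the at most $n^{2k}$ choices of $z,z'$
and apply Markov's inequality. It follows that whp every summand is at most $n^{-2K}$. Moreover,
the probability that some closed set has fewer than $b$ states is at most
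$\sum_{j=1}^{b-1}\binom nj(j/n)^{dj}=O(1/n)$. So whp $\chi=1$ on all of $\Omega_k$.

\subsection{A switching}

Fix $z,z'$. Let $w_1,\dots,w_4$ be independent uniform words of length $t$, and put
\[
 y_1=z\cdot w_1,\qquad y_2=z'\cdot w_2,\qquad y_3=z\cdot w_3,\qquad y_4=z'\cdot w_4 .
\]
Thus there are four groups of $k$ tokens, and group $i$ reads $w_i$ and ends at $y_i$. Expanding
the square shows that the left-hand side of~\eqref{eq:second} equals $2\,\EE[Y]$, where
\[
 Y=\bigl(\one[y_1=y_3,\ y_2=y_4]-\one[y_1=y_4,\ y_2=y_3]\bigr)\prod_{i=1}^4\chi(y_i).
\]
Let $Z$ be the set of states that can be reached in at most $b$ steps from a coordinate of one of
$y_1,\dots,y_4$. Consider the $2k$ moves made at step $\tau$ by groups 1 and 2. We call $\tau$
\emph{isolated} if each of these moves uses an edge whose source is outside $Z$ and which is used
in no other of the $4kt$ moves.

\begin{lemma}\label{lem:switch}
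We have $\EE[Y]\le\PP\{Y\ne0\text{ and no step is isolated}\}$.
\end{lemma}

\begin{proof}
A \emph{configuration} consists of a table and four words. All configurations are equally likely.
Take one with an isolated step, and let $\tau$ be the first such step. For $1\le i\le k$, let $e_i$
and $e_i'$ be the edges used at step $\tau$ by the $i$-th tokens of groups 1 and 2. Exchange the
targets of $e_i$ and $e_i'$ for every $i$. Also exchange the last $t-\tau$ letters of $w_1$ with
those of $w_2$.

The modified edges were used in no other move. Hence groups 3 and 4 move as before, and so do
groups 1 and 2 in their first $\tau-1$ steps. At step $\tau$, each of groups 1 and 2 uses the same
edges as before, but lands on the old position of the other group. From then on it follows the old
path of the other group. Thus $y_1$ and $y_2$ are exchanged.

No edge with source in $Z$ has changed, so $Z$ and the product of the $\chi(y_i)$ are the same as
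before. Therefore $Y$ changes sign. Furthermore, at every step the multiset of edges used by groups
1 and 2 together is unchanged. (Recall that an edge is named by its source and its letter.) So the
set of isolated steps is unchanged, and applying the operation twice restores the configuration.
It follows that the configurations with an isolated step contribute $0$ to $\EE[Y]$. Finally,
$|Y|\le1$.
\end{proof}

\subsection{Finding an isolated step}

\begin{lemma}\label{lem:isolated}
If $C$ is large enough, then $\PP\{Y\ne0\text{ and no step is isolated}\}\le n^{-J+o(1)}$,
uniformly in $z,z'$.
\end{lemma}

\begin{proof}
Place all $4k$ tokens at their starting states. Let the groups read their words one group after
another, drawing each letter only when it is needed. Since $t\le\log^2n$, Lemma~\ref{lem:coll}
shows that $J$ or more collisions occur with probability at most $n^{-J+o(1)}$. Let $\mathcal B$ be
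the event that $Y\ne0$ and there are fewer than $J$ collisions.

Consider a moment at which $s$ states have been seen and there have been fewer than $J$
collisions. Then fewer than $s+J$ edges have been revealed. Every tip is occupied by a token, so
there are at most $4k$ tips. Every other seen state has a revealed edge, and a saturated state has
at least two. Hence
\begin{equation}\label{eq:sat}
 \text{there are fewer than $J+4k=b$ saturated states.}
\end{equation}

Fix a token $\xi$. Cut its $t$ steps into blocks of $b$ steps, with fewer than $b$ left over. A
block is a \emph{trial} if the following hold at its start: there have been fewer than $J$
collisions, the tokens of the group of $\xi$ are at distinct states, $\xi$ is not at a tip, and
$\xi$ can reach an unsaturated state along revealed edges. A trial \emph{succeeds} if during it
$\xi$ reveals an edge, or some state becomes saturated, or two tokens of the group meet.

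Given the past, a trial succeeds with probability at least $d^{-b}$. To see this, take a shortest
revealed path from $\xi$ to an unsaturated state $v$. By~\eqref{eq:sat} it has at most $b-1$ edges.
Suppose that the next letters lead $\xi$ along it. If $v$ has become saturated by then, or another
token of the group is also at $v$, the trial has succeeded. Otherwise at least one choice of the
following letter makes $\xi$ reveal an edge.

Now assume $\mathcal B$. Since $\chi(y_i)=1$ for all $i$, no two tokens of a group ever meet. Also,
$\xi$ can always reach an unsaturated state along revealed edges. Otherwise it would lie in a
closed set of saturated states, which has size less than $b$ by~\eqref{eq:sat}, and it would end
there. So every block that starts with $\xi$ away from a tip is a trial.

By Observation~\ref{obs:tip}, once $\xi$ has revealed an edge it stays at tips until it makes a
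collision. So if $\xi$ reveals an edge in a trial, it makes a collision between the start of that
trial and the start of the next one, if there is a next one. Thus $\xi$ reveals edges in at most
$J$ trials, and by~\eqref{eq:sat} at most $b+J$ trials succeed. With
$R=\lfloor t/(16kb)\rfloor$, Chernoff's bound gives
\[
 \PP\{\mathcal B\text{ and some token has at least $R$ trials}\}
 \le4k\,\PP\{\Bin(R,d^{-b})\le b+J\}\le4k\,e^{-Rd^{-b}/8}\le n^{-J},
\]
provided that $C$ is large enough.

It remains to find an isolated step when $\mathcal B$ holds and every token has fewer than $R$
trials. A token can move along a previously revealed edge only in a trial, in a block in which it
makes a collision, or in the leftover steps. So there are at most $4kb(R+J)$ such moves. At most
twice as many moves use an edge that is used more than once. In addition, at most $4kd^{b+2}$ edges
have their source in $Z$. The number of steps that are not isolated is therefore at most
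\[
 8kb(R+J)+4kd^{b+2}\le t/2+O(1)<t. \qedhere
\]
\end{proof}

Lemmas~\ref{lem:switch} and~\ref{lem:isolated} give~\eqref{eq:second}, and
Theorem~\ref{thm:rank} is proved.

\section{Pairs of states}\label{sec:pairs}

By Theorem~\ref{thm:diam} there is a positive integer $\kappa=\kappa(d)$ such that whp
\begin{equation}\label{eq:kappa}
 d^{\diam(\Dn)}\le n^\kappa .
\end{equation}
For the rest of the paper we fix
\[
 N=n^{\kappa+7},\qquad \eta=N^{-10},\qquad K=10(\kappa+7)+5,\qquad \ell=\lceil C_0\log n\rceil .
\]
Here $C_0=C_0(d)$ is so large that $d^{-\ell}\le n^{-2}$ and Theorem~\ref{thm:rank} applies with
$t=\ell$ and $k\in\{1,2\}$. Note that $n^{4-K}\le\eta/2$. The order of these choices matters. The
lower bounds proved below are all at least $1/N$, and $N$ does not depend on $C_0$.

We write $P=Q_1$ and $Q=Q_2$. Measures are row vectors, functions are column vectors, and
$\ip{m}{G}$ is the integral of $G$ against $m$.

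\begin{lemma}\label{lem:one}
Whp there is a unique minimal closed set $V$, and the stationary distribution $\pi$ of $P$, which
is supported on $V$, satisfies
\[
 \min_{x\in V}\pi(x)\ge1/N,\qquad
 \norm{P^t(x,\cdot)-\pi}_1\le\eta\quad(x\in[n],\ t\ge\ell).
\]
\end{lemma}

\begin{proof}
Summing~\eqref{eq:minor} for $k=1$ over $y'$ and then over $y$ gives
$\norm{P^\ell(x,\cdot)-P^\ell(x',\cdot)}_1\le\eta$ for all $x,x'$. This excludes two disjoint
closed sets. Averaging over $x'$ with law $\pi$ gives the second bound for $t=\ell$, and hence for
all $t\ge\ell$. Some state of $V$ has stationary mass at least $1/n$, and it reaches every $x\in V$
in at most $\diam(\Dn)$ steps. By stationarity and~\eqref{eq:kappa}, $\pi(x)\ge n^{-1-\kappa}$.
\end{proof}

\subsection{The meeting rate}

Let $h=Q^\ell\one$, so that $h(z)$ is the probability that two tokens started at $z$ do not meet in
$\ell$ steps. Let $z_0=(1,2)$. When $h(z_0)>0$, define
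\[
 \rho=\frac{Q^\ell(z_0,\cdot)}{h(z_0)},\qquad \gamma=1-\ip{\rho}{Q\one}.
\]
Thus $\rho$ is the law of the pair at time $\ell$ given that it has not met, and $\gamma$ is the
conditional probability that it meets in the next step.

\begin{lemma}\label{lem:rate}
We have $h(z_0)\to1$ and $n\gamma\to1$ in probability.
\end{lemma}

\begin{proof}
Lemmas~\ref{lem:coll} and~\ref{lem:clean} give $\EE[1-h(z_0)]=O(\ell^2/n)$. Given the table, the
probability that tokens started at $z_0$ first meet at step $\ell+1$ is $\gamma h(z_0)$. Write it
as $q+q'$, where $q$ is the contribution of clean meetings. The same two lemmas give
$\EE[q']=O(\ell^4/n^2)$, so $nq'\to0$ in probability. A clean meeting at step $\ell+1$ consists of
$2\ell+1$ revealed edges without a collision, followed by one edge with a prescribed target. Hence
$\EE[q]=(1-o(1))/n$.

To bound $\EE[q^2]$, condition on an exploration in which a word $w$ has produced such a meeting.
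Each seen state then has at most one revealed edge. Let a second pair of tokens start at $z_0$ and
read an independent word $w'$. Suppose that they have not met by time $\ell$. If one of them is
then at a tip, they meet in the next step with probability $1/n$. If neither is at a tip, there are
two possibilities. The first is that $w$ and $w'$ agree in their first $\ell$ letters. Otherwise
both tokens reveal an edge at the first disagreement, and by Observation~\ref{obs:tip} each of them
must have made a collision. Therefore
\[
 \EE[q^2]\le\EE[q]\Bigl(\frac1n+d^{-\ell}+O(\ell^4/n^2)\Bigr)=\frac{1+o(1)}{n^2}.
\]
By Chebyshev's inequality, $nq\to1$ in probability.
\end{proof}

\begin{prop}\label{prop:decay}
Whp, for every signed measure $m$ on $\Omega_2$, every function $G$ on $\Omega_2$ and every
$j\ge0$,
\begin{align}
 \bigl|mQ^\ell G-\ip mh\ip\rho G\bigr|&\le\eta\norm m_1\norm G_\infty,\label{eq:rankone}\\
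 \bigl|\rho Q^jG-\ip{\rho}{Q^j\one}\ip\rho G\bigr|&\le2\eta\norm G_\infty,\label{eq:quasi}\\
 \bigl|mQ^{\ell+1}G-(1-\gamma)\,mQ^\ell G\bigr|&\le4\eta\norm m_1\norm G_\infty.\label{eq:decay}
\end{align}
\end{prop}

\begin{proof}
We may assume that $h(z_0)\ge1/2$ and that~\eqref{eq:minor} holds for $k=2$ and $t=\ell$. Multiply
$B(z,z_0;y,y')$ by $m(z)G(y)$ and sum over $z,y,y'$. The result is
$h(z_0)\bigl(mQ^\ell G-\ip mh\ip\rho G\bigr)$, and its absolute value is at most
$n^{4-K}\norm m_1\norm G_\infty$. This proves~\eqref{eq:rankone}.

For~\eqref{eq:quasi}, apply~\eqref{eq:rankone} to $m=Q^j(z_0,\cdot)/h(z_0)$. This measure satisfies
$\norm m_1\le2$ and $mQ^\ell=\rho Q^j$. For~\eqref{eq:decay}, apply~\eqref{eq:rankone} to the
function $QG$, then~\eqref{eq:quasi} with $j=1$, and then~\eqref{eq:rankone} to $G$.
\end{proof}

\subsection{Pairs that can avoid meeting}

Two distinct states $x,y$ are \emph{twins} if $x\cdot a=y\cdot a$ for every letter $a$. Clearly $h$
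vanishes on twins. We cannot ignore them, since for $d=2$ their expected number does not tend to
zero.

\begin{lemma}\label{lem:twins}
Whp $h(z)\ge1/n$ for every $z\in\Omega_2$ that is not a pair of twins.
\end{lemma}

\begin{proof}
Call $z$ \emph{weak} if $h(z)<1/(2d)$. Fix $z$ and two letters $a\ne a'$. Take independent uniform
words of length $\ell$, conditioned to begin with $a$ and with $a'$ respectively. If $z$ is weak,
both words lead to a meeting with probability at least $1/4$. Explore the two words in turn, each
until its tokens meet. Two meetings need at least two collisions. Indeed, if there were only one,
the first meeting would be clean by Lemma~\ref{lem:clean}. The second pair of tokens would then
reveal two edges in its first step and stay at distinct tips. By Lemma~\ref{lem:coll}, $z$ is weak
with probability $O(\ell^4/n^2)$. So whp at most $\log^5n$ states belong to weak pairs.

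For $z\in\Omega_2$, let $S_j$ be the set of all coordinates of those pairs $z\cdot u$ with
$|u|\le j$ that lie in $\Omega_2$. Put $r=\lceil6\log_2\log n\rceil$, and reveal successively all
edges with sources in $S_0,S_1,\dots,S_{r-1}$. This exploration has polylogarithmic size. By
Lemma~\ref{lem:coll} and a union bound, whp it has at most two collisions for every $z$.

Assume both events, and let $j<r$. After the edges with sources in $S_j$ have been revealed, at
least $2+d|S_j|-2=d|S_j|$ states have been seen. A seen state outside $S_{j+1}$ is the meeting
state of two states of $S_j$ under some letter. It is thus the target of a collision, and there are
at most two such states. Hence
\[
 |S_{j+1}|\ge2|S_j|-2 .
\]
If $z$ is not a pair of twins, at most $d-1$ letters merge it, so the same count gives
$|S_1|\ge2d-(d-1)\ge3$. It follows that $|S_r|\ge2^{r-1}>\log^5n$. Hence some pair
$z\cdot u\in\Omega_2$ with $|u|\le r$ is not weak, and
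\[
 h(z)\ge Q^{|u|+\ell}\one(z)\ge d^{-r}/(2d)\ge1/n. \qedhere
\]
\end{proof}

\subsection{Pairs with different labels}

For a real function $\psi$ on the states, put $\Delta_\psi(x,y)=\frac12(\psi(x)-\psi(y))^2$.

\begin{lemma}\label{lem:labels}
Whp $\ip{\rho}{\Delta_\phi}\ge n^{-\kappa-6}$ for every labelling $\phi$ that is not constant on
$V$.
\end{lemma}

\begin{proof}
We first show that, uniformly over words $w,w'\in\Sigma^\ell$, the images $[n]\cdot w$ and
$[n]\cdot w'$ intersect whp. Let $g=\lceil n^{2/3}\rceil$. In each of $g$ runs, place a token at an
unseen state and let it read $w$. Then make $g$ such runs with $w'$. At most $2g(\ell+1)$ states
are seen, so each run has a collision with conditional probability $o(1)$. Thus whp at least $g/2$
of the first $g$ runs have no collision, and these end at distinct states. Given this, each later
run reveals its last edge and hits one of these states with conditional probability at least
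$g/(4n)$. All of them miss with probability at most $e^{-g^2/(4n)}=o(1)$.

By Markov's inequality we may therefore fix a table for which $[n]\cdot W$ and $[n]\cdot W'$
intersect with probability $1-o(1)$, where $W,W'$ are independent and uniform on $\Sigma^\ell$. We
also assume~\eqref{eq:kappa} and the conclusions of Lemma~\ref{lem:one} and
Proposition~\ref{prop:decay}.

Call $y\in\Omega_2$ \emph{heavy} if $\rho(y)\ge n^{-6}$, and let $\mathcal G$ be the undirected
graph on $[n]$ formed by the heavy pairs. The other pairs have total $\rho$-mass at most $n^{-4}$.
By~\eqref{eq:rankone} and a union bound over starting pairs, $[n]\cdot W$ is a clique of
$\mathcal G$ with probability at least $1-n^2(n^{-4}+\eta)$. Let $X,X'$ have law $\pi$ and be
independent of each other and of $W,W'$. Then $X\cdot W$ and $X'\cdot W'$ are independent with law
$\pi$, and they lie in the same component of $\mathcal G$ with probability $1-o(1)$. So some
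component $U$ has $\pi(U)>1-1/(d+1)$. For each letter $a$, stationarity shows that the law of
$X\cdot a$ is at most $d\pi$. Hence there is a state $x_a\in U$ with $x_a\cdot a\in U$.

Suppose that $\phi(x\cdot s)=\phi(x'\cdot s)$ for every heavy pair $(x,x')$ and every word $s$ of
length at most $\diam(\Dn)$. For such $s$, the function $x\mapsto\phi(x\cdot s)$ takes a single
value $f(s)$ on $U$. If $as$ is also of length at most $\diam(\Dn)$, then
\[
 f(as)=\phi(x_a\cdot as)=f(s).
\]
By induction on the length, $f$ is constant. A state of $U\cap V$ reaches every state of $V$ by
such a word, so $\phi$ is constant on $V$.

If $\phi$ is not constant on $V$, it follows that
$\rho Q^j\Delta_\phi\ge2n^{-6}d^{-j}\ge2n^{-\kappa-6}$ for some $j\le\diam(\Dn)$.
By~\eqref{eq:quasi}, $\ip\rho{\Delta_\phi}\ge2n^{-\kappa-6}-4\eta\ge n^{-\kappa-6}$.
\end{proof}

\section{Signatures}\label{sec:sign}

In this section and the next, the table is fixed. We assume that $\gamma\ge1/(2n)$ and that the
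conclusions of Proposition~\ref{prop:decay} and Lemmas~\ref{lem:one}, \ref{lem:twins}
and~\ref{lem:labels} hold. This is the case whp. The labelling $\phi$ is arbitrary.

For a signed measure $v$ on $V$ and a word $s$, let $v\cdot s$ be the image of $v$ under
$x\mapsto x\cdot s$. The \emph{signature} of $v$ is the vector
\[
 \sigma(v)=\bigl(\ip{v\cdot s}{\phi}\bigr)_{s\in\Sigma^\ell}.
\]
On such vectors we use the Euclidean norm $\norm\alpha^2=d^{-\ell}\sum_s\alpha(s)^2$. The map
$\sigma$ is linear and $\norm{\sigma(v)}\le\norm v_1$. We write $\sigma(x)$ for the signature of
the unit mass at $x$.

The examples only give access to the measures $\pi\cdot u$ for short words $u$. The first lemma
shows that these are enough to represent every distribution on $V$.

\begin{lemma}\label{lem:span}
Every probability measure on $V$ can be written as $\sum_{u\in\Sigma^{\ell+1}}c_u\,(\pi\cdot u)$,
with real coefficients satisfying $\sum_uc_u=1$ and $\sum_u|c_u|\le N$.
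\end{lemma}

\begin{proof}
Let $\psi$ be a function on $V$ with $\norm\psi_\infty=1$, extended by zero. Let $m$ be the
restriction of $\pi\otimes\pi$ to $\Omega_2$, and let $W_t$ be uniform on $\Sigma^t$. Expanding
$\Delta_\psi$ and using stationarity, we get
\[
 mQ^t\Delta_\psi=\ip\pi{\psi^2}-\bE\bigl[\ip{\pi\cdot W_t}\psi^2\bigr].
\]
In particular $mQ^\ell\Delta_\psi\le\ip\pi{\psi^2}$. Since $\norm{\Delta_\psi}_\infty\le2$, it
follows from~\eqref{eq:decay} that
\[
 \bE\bigl[\ip{\pi\cdot W_{\ell+1}}\psi^2\bigr]\ge\gamma\ip\pi{\psi^2}-8\eta
 \ge\frac1{2nN}-8\eta\ge\frac1{N^2}.
\]
Thus $N\max_u|\ip{\pi\cdot u}\psi|\ge\norm\psi_\infty$ for every function $\psi$ on $V$. If a
probability measure $\mu$ on $V$ were outside the convex hull of the vectors $\pm N(\pi\cdot u)$, a
separating hyperplane would give a function with
$\ip\mu\psi>N\max_u|\ip{\pi\cdot u}\psi|\ge\norm\psi_\infty$. This is impossible. So $\mu$ has a
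representation with $\sum_u|c_u|\le N$, and comparing total masses gives $\sum_uc_u=1$.
\end{proof}

The second lemma shows that a random letter does not amplify an error in a signature.

\begin{lemma}\label{lem:stable}
If $v$ is a signed measure on $V$ of total mass zero, then
\[
 \frac1d\sum_{a\in\Sigma}\norm{\sigma(v\cdot a)}^2\le\norm{\sigma(v)}^2+8\eta\norm v_1^2 .
\]
\end{lemma}

\begin{proof}
Let $m$ be the restriction of $-v\otimes v$ to $\Omega_2$. We have
$\phi(x)\phi(y)=1-\Delta_\phi(x,y)$, and $v$ has mass zero. Hence
$\bE[\ip{v\cdot W_t}\phi^2]=mQ^t\Delta_\phi$ for all $t$. For $t=\ell+1$ this is the left-hand side
of the claim, and for $t=\ell$ it is $\norm{\sigma(v)}^2$. Now apply~\eqref{eq:decay}.
\end{proof}

The third lemma shows that approximate signatures identify states.

\begin{lemma}\label{lem:sep}
Let $x,y\in V$. Either $\sigma(x)=\sigma(y)$ or $\norm{\sigma(x)-\sigma(y)}\ge1/N$. Moreover, $x$
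and $y$ are equivalent if and only if $\sigma(x)=\sigma(y)$ and $\phi(x)=\phi(y)$.
\end{lemma}

\begin{proof}
Suppose that $\phi$ is constant on $V$, or that $x$ and $y$ are equal or twins. Then
$\phi(x\cdot s)=\phi(y\cdot s)$ for every nonempty word $s$, and both claims hold. In the remaining
case, \eqref{eq:rankone} and Lemmas~\ref{lem:twins} and~\ref{lem:labels} give
\[
 \norm{\sigma(x)-\sigma(y)}^2=2\,(Q^\ell\Delta_\phi)(x,y)
 \ge2h(x,y)\ip\rho{\Delta_\phi}-4\eta\ge\frac2N-4\eta\ge\frac1{N^2}.
\]
In particular $x$ and $y$ are not equivalent.
\end{proof}

\section{The algorithm}\label{sec:alg}

We now prove Theorem~\ref{thm:main}. The first three stages reconstruct the minimal automaton of
$V$, and they are run only when $L\ge3\ell+2$. The last stage deals with the initial state. Recall
that $N$, $1/\eta$ and $d^\ell$ are bounded by polynomials in $n$. All $o(1)$ terms below are
uniform in $x_0$, $\phi$, $L$ and $\eps$.

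\subsection{Averages over suffixes}\label{sec:avg}

Put $F(s)=\ip{\pi\cdot s}\phi$. If $|s|\le2\ell+2$ and $W$ is uniform on $\Sigma^L$, then
\[
 \bE\bigl[d^{|s|}\,\one[W\text{ ends in }s]\,\phi(x_0\cdot W)\bigr]
 =\sum_xP^{L-|s|}(x_0,x)\,\phi(x\cdot s).
\]
By Lemma~\ref{lem:one}, this is within $\eta$ of $F(s)$. Let $\hat F(s)$ be the empirical version
of the left-hand side, computed from $nd^{4\ell+4}\eta^{-2}$ examples. By Hoeffding's inequality
and a union bound, with probability $1-o(1)$,
\begin{equation}\label{eq:est}
 |\hat F(s)-F(s)|\le2\eta\qquad(|s|\le2\ell+2).
\end{equation}
We condition on examples for which this holds.

For a vector $c$ indexed by $\Sigma^{\ell+1}$, let $\mu(c)=\sum_uc_u(\pi\cdot u)$. For a letter $a$
and $s\in\Sigma^\ell$, let
\[
 (Hc)(s)=\sum_uc_u\hat F(us),\qquad (H_ac)(s)=\sum_uc_u\hat F(uas).
\]
The algorithm knows the matrices $H$ and $H_a$. By~\eqref{eq:est},
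\begin{equation}\label{eq:H}
 \norm{Hc-\sigma(\mu(c))}\le2\eta\norm c_1,\qquad
 \norm{H_ac-\sigma(\mu(c)\cdot a)}\le2\eta\norm c_1 .
\end{equation}

\subsection{A simulated walk}

Let $T=N^2$ and $\mathcal C=\{c:\sum_uc_u=1,\ \norm c_1\le N\}$. Let $c^{(0)}$ be any coordinate
unit vector. For $j=1,\dots,3T$, the algorithm does the following.
\begin{enumerate}[(i)]
\item Draw a uniform letter $a_j$, independently of the past.
\item Find $\tilde c^{(j)}\in\mathcal C$ that minimises $\norm{Hc-H_{a_j}c^{(j-1)}}$ over
$c\in\mathcal C$.
\item Round all coordinates of $\tilde c^{(j)}$ but one to the nearest multiple of
$\eta/(2d^{\ell+1})$, and adjust the last one so that the sum is $1$. Call the result $c^{(j)}$.
\end{enumerate}
Then $\norm{c^{(j)}-\tilde c^{(j)}}_1\le\eta$ and $\norm{c^{(j)}}_1\le2N$. After writing $c$ as a
difference of two nonnegative vectors, (ii) is the minimisation of a convex quadratic function with
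rational coefficients under polynomially many linear constraints. Such problems can be solved
exactly in polynomial time~\cite{KTK}. The rounding keeps the size of the input polynomial
throughout.

Let $\mu_j=\mu(c^{(0)})\cdot a_1\cdots a_j$. This is a probability measure on $V$, unknown to the
algorithm. The algorithm's estimate of its signature is $\hat\sigma_j=Hc^{(j)}$.

\begin{prop}\label{prop:track}
For $0\le j\le3T$, we have $\bE\norm{\hat\sigma_j-\sigma(\mu_j)}^2\le300(j+1)\eta N^2$.
\end{prop}

\begin{proof}
Put $v_j=\mu(c^{(j)})-\mu_j$. This measure has mass zero, $\norm{v_j}_1\le3N$, and $v_0=0$. Let
$j\ge1$. By Lemma~\ref{lem:span} there is $c^*\in\mathcal C$ with $\mu(c^*)=\mu_j$. The vector
$H\tilde c^{(j)}$ is the Euclidean projection of $H_{a_j}c^{(j-1)}$ onto the compact convex set
$H\mathcal C$, which contains $Hc^*$. Hence
\[
 \norm{H\tilde c^{(j)}-Hc^*}\le\norm{H_{a_j}c^{(j-1)}-Hc^*}.
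\]
By~\eqref{eq:H}, replacing these four vectors by the corresponding signatures costs at most
$10\eta N$ in total. Replacing $\tilde c^{(j)}$ by $c^{(j)}$ then costs at most $\eta$. Since
$\mu_j=\mu_{j-1}\cdot a_j$, we obtain
\[
 \norm{\sigma(v_j)}\le\norm{\sigma(v_{j-1}\cdot a_j)}+11\eta N .
\]
The first term on the right is at most $3N$, so squaring gives
\[
 \norm{\sigma(v_j)}^2\le\norm{\sigma(v_{j-1}\cdot a_j)}^2+67\eta N^2 .
\]
The letter $a_j$ is independent of $v_{j-1}$. By Lemma~\ref{lem:stable},
\[
 \bE\norm{\sigma(v_j)}^2\le\bE\norm{\sigma(v_{j-1})}^2+(72+67)\eta N^2,
\]
and therefore $\bE\norm{\sigma(v_j)}^2\le139j\eta N^2$. The claim follows, because
$\norm{\hat\sigma_j-\sigma(\mu_j)}\le\norm{\sigma(v_j)}+4\eta N$ by~\eqref{eq:H}.
\end{proof}

\subsection{Reading off the giant component}

We claim that each of the following holds with probability $1-o(1)$.
\begin{enumerate}[(a)]
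\item For all $j\ge T$, the measure $\mu_j$ is the unit mass at a state $X_j\in V$.
\item The walk $(X_j)$ uses every edge with source in $V$ between times $2T$ and $3T$.
\item For all $j\le3T$, we have $\norm{\hat\sigma_j-\sigma(\mu_j)}<1/(4N)$.
\item For all $j\le3T-\ell$, the vectors $\hat\sigma_j$ and $\sigma(\mu_j)$ differ by less than $1$
in the coordinate $a_{j+1}\cdots a_{j+\ell}$.
\end{enumerate}

For (a), fix $z\in\Omega_2$ and let $p_t=Q^t\one(z)$. For $t\ge\ell$, applying~\eqref{eq:decay} to
$m=Q^{t-\ell}(z,\cdot)$ and $G=\one$ gives $|p_{t+1}-(1-\gamma)p_t|\le4\eta$. Hence
\begin{equation}\label{eq:geom}
 \bigl|p_t-(1-\gamma)^{t-\ell}h(z)\bigr|\le4\eta/\gamma\le8n\eta\qquad(t\ge\ell).
\end{equation}
So $p_T=o(n^{-2})$, and with probability $1-o(1)$ the word $a_1\cdots a_T$ merges all pairs.

On this event, $X_j=x\cdot a_1\cdots a_j$ for any fixed $x\in V$, so it is enough to prove (b) for
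this random walk. Cut the steps between $2T$ and $3T$ into blocks of length $\ell+1$. By
Lemma~\ref{lem:one}, a given edge with source in $V$ is used in the last step of a block with
conditional probability at least $(1/N-\eta)/d$. Thus some edge is missed with probability at most
$dn\exp(-\lfloor T/(\ell+1)\rfloor/(2dN))=o(1)$.

For (c) and (d), Proposition~\ref{prop:track} gives
\[
 \sum_{j\le3T}\bE\norm{\hat\sigma_j-\sigma(\mu_j)}^2=O(T^2\eta N^2)=O(N^{-4}).
\]
By Markov's inequality, (c) fails with probability $O(N^{-2})$. The word $a_{j+1}\cdots a_{j+\ell}$
is uniform and independent of $(\hat\sigma_j,\mu_j)$. So the mean square of the difference in (d)
is also $\bE\norm{\hat\sigma_j-\sigma(\mu_j)}^2$, and (d) fails with probability $O(N^{-4})$.

Assume (a)--(d). For $2T\le j\le3T$, let $\hat\phi_j$ be the sign of
$\hat\sigma_{j-\ell}(a_{j-\ell+1}\cdots a_j)$. By (a) and (d), $\hat\phi_j=\phi(X_j)$. The
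algorithm puts two times $i,j\in[2T,3T]$ in the same class if
\[
 \norm{\hat\sigma_i-\hat\sigma_j}<\frac1{2N}\qquad\text{and}\qquad\hat\phi_i=\hat\phi_j .
\]
By (c) and Lemma~\ref{lem:sep}, this happens exactly when $X_i$ and $X_j$ are equivalent. The
algorithm takes the classes as states and labels the class of $j$ with $\hat\phi_j$. For $j<3T$ it
lets the letter $a_{j+1}$ lead from the class of $j$ to the class of $j+1$. By (b), all states and
transitions appear. The result is the minimal automaton of $V$, which proves part (ii) of
Theorem~\ref{thm:main}. If the construction does not produce a well-defined table, the algorithm
stops and reports failure.

\subsection{The initial state}\label{sec:initial}

Let $\mathcal A$ consist of the automaton just found and of two absorbing states, one with each
label. If $L<3\ell+2$, it consists of these two states only. Put
\[
 r_0=3\ell+2+\ell\left\lceil\frac{\log(2/\eps)}{\log(1/\eta)}\right\rceil=O(\log(n/\eps)),
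 \qquad r=\min\{L,r_0\}.
\]
The output will be a complete $d$-ary tree that reads the first $r$ letters, with each leaf
$u\in\Sigma^r$ identified with a state $q_u$ of $\mathcal A$. The inner nodes get arbitrary labels.

For a state $q$ of $\mathcal A$, let $e(u,q)$ be the probability that an example begins with $u$
and that $\mathcal A$, started at $q$ on the remaining letters, gives the wrong label. The error of
the output is $\sum_ue(u,q_u)$. Some choice of the states $q_u$ has error at most $\eps/2$. Indeed,
if $r=L$, the absorbing states give error zero. If $r=r_0<L$, let $q_u$ be the class of
$x_0\cdot u$ whenever this state is in $V$. Since $V$ is closed, Lemma~\ref{lem:one} bounds the
error by
\[
 P^{r}(x_0,[n]\setminus V)\le\eta^{\lfloor r/\ell\rfloor}\le\eps/2 .
\]

The algorithm estimates all $e(u,q)$ to within $\eps/(4d^r)$ from new examples. By Hoeffding's
inequality, $O(nd^{2r}\eps^{-2})$ examples achieve this with probability $1-o(1)$. For each $u$ it
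then chooses the state with the smallest estimate. The resulting error exceeds the best possible
one by at most $\eps/2$, so it is at most $\eps$.

Every stage uses $(n/\eps)^{O(1)}$ examples and time $L(n/\eps)^{O(1)}$, and the total probability
of failure is $o(1)$. This completes the proof of Theorem~\ref{thm:main}. \qed

\section{Applications}\label{sec:app}

\subsection{Meeting times}

The approach to learning proposed in~\cite{FR} depends on the time that two states need to meet
when they read the same random word. Our estimates determine this time. The answer agrees with
the one found in~\cite{QS} for independent walks.

\begin{thm}\label{thm:meet}
Let $\tau$ be the first time at which two fixed distinct states of $\Dn$ meet when they read the
same infinite uniform word. Then, for every $s>0$,
\[ \bP\{\tau>sn\}\to e^{-s}
\]
in probability.
\end{thm}

\begin{proof}
By symmetry we may start from $z_0$. Apply~\eqref{eq:geom} with $t=\lfloor sn\rfloor$ and use
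Lemma~\ref{lem:rate}.
\end{proof}

\subsection{Statistical queries and noise}

The algorithm uses the examples only in Sections~\ref{sec:avg} and~\ref{sec:initial}. In both
places it needs only the expectations of polynomially many bounded, efficiently computable
functions of one example, to inverse polynomial accuracy. It is therefore a statistical query
algorithm in the sense of Kearns~\cite{Kearns}. In particular, the lower bound of~\cite{AEKR} for
random automata does not extend to the uniform distribution on words.

Each of these functions is affine in the label. Suppose that the labels of the examples are flipped
independently with a known probability $\beta<1/2$. Dividing the observed labels by $1-2\beta$
leaves all the expectations equal to their noiseless values. Hence Theorem~\ref{thm:main} remains
true with noise, with the number of examples and the running time multiplied by a polynomial in
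$1/(1-2\beta)$.

\end{document}
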